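# The Andreotti–Grauert theorem up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a smooth bounded domain whose Levi form has at most $q-1$ negative eigenvalues at every boundary point. Then $\bar\partial$ is solvable for $(0,q)$-forms in the interior of $\Omega$. We ask whether it is solvable in $L^2$, and smoothly up to the boundary, as it is when $q=1$. For every $2\le q\le n-1$ we give an explicit real-algebraic domain of this kind on which $\bar\partial$ does not have closed range in $L^2$. For $q=n-1$ we prove that the Levi condition is nevertheless necessary and sufficient for solvability in $C^\infty(\overline\Omega)$. For $4\le q\le n-2$ we show that it does not even imply local solvability in extendible distributions.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$ is a bounded domain with $C^\infty$ boundary $b\Omega$, and $1\le q\le n-1$. Consider the condition

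$$(L_q)\qquad\text{the Levi form has at most } q-1 \text{ negative eigenvalues at every point of } b\Omega .$$

By Andreotti–Grauert [AG] and Eastwood–Vigna Suria [EV], $(L_q)$ holds if and only if the Dolbeault groups $H^{0,j}(\Omega)$ vanish for all $j\ge q$. There are two basic questions at the boundary.

1. Does $(L_q)$ imply that $\bar\partial:L^2_{0,q-1}(\Omega)\to L^2_{0,q}(\Omega)$ has closed range?
2. Does $(L_q)$ imply that every $\bar\partial$-closed $f\in C^\infty_{0,q}(\overline\Omega)$ equals $\bar\partial u$ with $u\in C^\infty_{0,q-1}(\overline\Omega)$?

### Previous results

For $q=1$ both answers are yes, by Hörmander [Hö] and Kohn [K]. For $q\ge2$ the known results need additional hypotheses.

* If the Levi form has at least $n-q$ *positive* eigenvalues, then condition $Z(q)$ holds and there are subelliptic estimates [Hö, FK]. See Chakrabarti–Harrington–Raich [CHR] for recent vanishing theorems in this case.
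* Degenerate Levi forms were treated by Ho [Ho] when all sums of $q$ eigenvalues are nonnegative, and by Michel [M] when the number of negative eigenvalues is constant. Zampieri and Baracco [Z, BZ] obtained boundary regularity under a trace condition along a subbundle.
* The most general sufficient condition for closed range is the weak $Z(q)$ condition of Harrington and Raich [HR1]. It requires an auxiliary $C^2$ field of Hermitian matrices adapted to the Levi form.
* In [HR2], the starting point of this paper, the same authors assume $(L_q)$ and at least $n-q-1$ positive eigenvalues. They prove closed range under a further hypothesis on third and fourth order invariants, which forces the degenerate points to be isolated.
* Conversely, they show in [HR3] that the weighted estimates behind these methods force $(L_q)$ when $b\Omega$ is connected.

To my knowledge, neither question had been decided for any $q\geq 2$.

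### New results

The first theorem answers Question 1 in all remaining cases.

**Theorem A.** *Let $2\le q\le n-1$. Write $Z=(z,\xi,w)\in\mathbb C^q\times\mathbb C^{n-q-1}\times\mathbb C$ and $x=\operatorname{Re}z$. Put*

$$P(x)=x_1\cdots x_q\,(x_1+\dots+x_q),\qquad \Omega=\{\operatorname{Re}w+|\xi|^2-P(x)^2+|Z|^{12(q+1)}<0\}.$$

*Then $\Omega$ is a bounded domain with smooth real-algebraic boundary. Its Levi form has at least $n-2$ positive eigenvalues at every boundary point except $0$. At $0$ it is positive semidefinite of rank $n-q-1$.*

*The operator $\bar\partial:L^2_{0,q-1}(\Omega)\to L^2_{0,q}(\Omega)$ does not have closed range. Moreover, for $0\le s<1/(48(q+1))$ there is a $\bar\partial$-closed $(0,q)$-form in the Sobolev space $W^s(\Omega)$ with no solution in $L^2(\Omega)$.*

This domain satisfies the eigenvalue hypotheses of [HR2], and it satisfies $Z(q)$ except at one point. So a higher order hypothesis such as theirs cannot be omitted, whatever method is used.

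In the top degree, the Levi condition gives a complete characterization once a loss of derivatives is allowed.

**Theorem B.** *Let $n\ge2$. The following are equivalent.*

*(a) The Levi form of $b\Omega$ is nowhere negative definite, that is, $(L_{n-1})$ holds.*

*(b) Every $\bar\partial$-closed $f\in C^\infty_{0,n-1}(\overline\Omega)$ equals $\bar\partial u$ with $u\in C^\infty_{0,n-2}(\overline\Omega)$.*

*(c) Every such $f$ equals $\bar\partial u$ on $\Omega$ for some current $u$ on $\mathbb C^n$.*

*If these hold, then for each integer $k\ge0$, every closed $f\in C^{k+2n+4}_{0,n-1}(\overline\Omega)$ has a solution with $\|u\|_{C^k(\overline\Omega)}\le C_k\|f\|_{C^{k+2n+4}(\overline\Omega)}$.*

For $n\geq 6$, Theorem B fails already one degree lower, and no finite loss of derivatives repairs it.

**Theorem C.** *Let $4\le q\le n-2$. There is a smooth bounded domain $\Omega\subset\mathbb C^n$ with $0\in b\Omega$, and a $\bar\partial$-closed $f\in C^\infty_{0,q}(\overline\Omega)$, with the following properties.*

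*(a) The Levi form vanishes at $0$ and has at least $n-q$ positive eigenvalues at every other boundary point.*

*(b) There is no current $u$ on any neighborhood $U$ of $0$ such that $\bar\partial u=f$ on $U\cap\Omega$.*

Thus $(L_q)$ implies closed range only when $q=1$, and both questions are settled in $\mathbb C^3$. I do not settle Question 2 when $q\in\{2,3\}$ and $n\ge q+2$. Nor do I characterize the individual domains that have closed range in $L^2$.

### Sources of ideas

Proving nonsolvability by testing against concentrated forms goes back to Hörmander. The polynomial in Theorem A was suggested by potentials such as $x_1^2x_2^2$ in the theory of Witten Laplacians [HN]. Theorem B combines the classical reduction to a $\bar\partial$-closed extension problem (see [CS, Ch. 9]) with a quantitative form of the maximum principle for functions having one nonnegative Hessian eigenvalue [HM]. Theorem C uses the familiar fact that hyperbolic monodromy stretches homology exponentially. The new point there is that such monodromy can be placed in a boundary satisfying $(L_q)$.

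## 2. Preliminaries

Write $H\varphi$ for the complex Hessian of a real function $\varphi$, viewed as a Hermitian form. We write $\operatorname{ind}\varphi\le k$ if $H\varphi$ has at most $k$ negative eigenvalues at each point. Equivalently, at each point $H\varphi\ge0$ on some complex subspace of codimension $k$. If this holds on a dense set, it holds everywhere.

We have
$$H(G\circ\varphi)=G'(\varphi)\,H\varphi+G''(\varphi)\,|\partial\varphi|^2. \tag{2.1}$$
In particular, a nondecreasing function of a plurisubharmonic function has index at most $1$.

Counting dimensions gives the following fact.

**(2.2)** Suppose $\varphi+\psi$ is a defining function, $\operatorname{ind}\varphi\le k$, and $\psi$ is strictly plurisubharmonic at a boundary point. Then the Levi form has at least $n-1-k$ positive eigenvalues there.

If $\bar\partial u=f$ on $\Omega$ and $g$ is a smooth $(n,n-q)$-form with compact support in $\Omega$, then
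$$\int f\wedge g=(-1)^q\int u\wedge\bar\partial g. \tag{2.3}$$

Fix $\tau\in C^\infty(\mathbb R)$ with $\tau=1$ on $(-\infty,-2]$ and $\tau=0$ on $[-1,\infty)$. For a vector variable $z$, the symbols $dz$ and $d\bar z$ denote the wedge products of all the $dz_j$ and of all the $d\bar z_j$. When a group of variables is empty, the corresponding factors are omitted.

## 3. Proof of Theorem A

Put $m=q+1=\deg P$ and $l=n-q-1$. Write $z=x+iy$ and
$$\rho_0=\operatorname{Re}w+|\xi|^2-P(x)^2,\qquad \rho=\rho_0+|Z|^{12m}.$$

### The geometry

The set $\Omega$ is clearly bounded. Let $D_tZ=(tz,t^m\xi,t^{2m}w)$. For $Z\ne0$, the function
$$t^{-2m}\rho(D_tZ)=\rho_0(Z)+t^{-2m}|D_tZ|^{12m}$$
has positive derivative for $t>0$. Hence $d\rho\neq0$ on $\{\rho=0\}\setminus\{0\}$. Also $d\rho(0)\ne0$.

The same formula shows that $D_t\Omega\subset\Omega$ for $0<t\le1$. It also shows that, for small $t$, $D_t$ maps any given compact subset of the connected set $\{\rho_0<0\}\supset\Omega$ into $\Omega$. So $\Omega$ is connected.

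Where $P\ne0$, the function $v=-\log|P(x)|$ is locally convex, since $P$ is a product of real linear forms. We have $-P^2=-e^{-2v}$, so (2.1) and density give $\operatorname{ind}\rho_0\le1$. The function $|Z|^{12m}$ is strictly plurisubharmonic away from $0$. By (2.2), the Levi form has at least $n-2$ positive eigenvalues away from $0$. At $0$ it is $|\xi|^2$.

### A volume estimate

The failure of closed range comes from the shape of the set $\{P^2<\varepsilon\}$. It reaches far from the origin along hyperplanes, but most of its volume lies near the origin.

Let $\gamma=(q+\frac12)/m<1$. Any $q$ of the $m$ linear factors of $P$ are independent. So near any $x\neq0$, $P$ is a nonvanishing function times a product of distinct linear coordinates. Thus $|P|^{-\gamma}$ is locally integrable away from $0$. It is homogeneous of degree $-q-\frac12$, so
$$\int_{|x|\le R}|x|^2|P|^{-\gamma}\,dx=CR^{3/2}. \tag{3.1}$$

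Let $R>0$ be small and put $\varepsilon=R^{12m}$. All constants below are independent of $R$.

Choose $\kappa\in C_c^\infty(\{|x|<1/4\})$ equal to $1$ near $0$, and set
$$\chi_0(z)=\kappa(x)\big(\kappa(y)-i\,x\cdot\nabla\kappa(y)\big),\qquad \chi(z)=\chi_0(z/R).$$
Then $\chi_0=1$ near $0$, and $\bar\partial\chi_0=0$ on $\{x=0\}$. Hence $|\bar\partial\chi|\le C|x|R^{-2}$. The support of $\chi$ lies in $\{|z|\le R/2\}$. Since
$$\frac{\varepsilon}{\varepsilon+P^2}\le\Big(\frac{\sqrt\varepsilon}{|P|}\Big)^{\gamma}=R^{6q+3}|P|^{-\gamma},$$
(3.1) gives
$$\int_{\mathbb C^q}|\bar\partial\chi|^2\frac{\varepsilon}{\varepsilon+P^2}\,dV\le CR^{q}R^{-4}R^{6q+3}R^{3/2}=CR^{7q+1/2}. \tag{3.2}$$

### The test form

Let $b(\xi)=b_0(\xi/\sqrt\varepsilon)$, where $b_0$ is smooth, supported in the unit ball, and has integral $1$. Put $\Theta=\tau(\rho/\varepsilon)$ and
$$g=\frac{\chi(z)\,b(\xi)}{w+6\varepsilon}\;\bar\partial\Theta\wedge d\bar\xi\wedge dZ .$$

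Fix $(z,\xi)$ with $|z|\le R/2$ and $|\xi|^2\le\varepsilon$. If $|w|\le R/2$, then $|Z|\le R$, and so
$$0\le\rho-\operatorname{Re}w+P^2\le2\varepsilon. \tag{3.3}$$
In particular $\Theta=1$ near $w=-6\varepsilon$. Therefore $g$ is a smooth $(n,n-q)$-form with compact support in $\Omega$, and
$$\bar\partial g=\frac{b(\xi)}{w+6\varepsilon}\;\bar\partial\chi\wedge\bar\partial\Theta\wedge d\bar\xi\wedge dZ.$$

For the fixed $(z,\xi)$, let $S=\{w:-2\varepsilon\le\rho\le-\varepsilon\}$. We claim that
$$\int_S\frac{dA(w)}{|w+6\varepsilon|^2}\le\frac{C\varepsilon}{\varepsilon+P^2}. \tag{3.4}$$

By (3.3), the part of $S$ with $|w|\le R/2$ lies in the strip
$$P^2+2\varepsilon\le\operatorname{Re}(w+6\varepsilon)\le P^2+5\varepsilon.$$
It contributes at most $3\pi\varepsilon/(P^2+2\varepsilon)$.

As a function of $w$, $\rho$ is a small perturbation of $\operatorname{Re}w+|w|^{12m}$, which has $0$ as a regular value. So $S$ has area $O(\varepsilon)$, and the part with $|w|>R/2$ contributes $O(\varepsilon R^{-2})$. Since $\varepsilon+P^2\le CR^2$, this proves (3.4).

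Now $|\bar\partial\Theta|\le C/\varepsilon$, and the support of $b$ has volume $O(\varepsilon^l)$. By (3.2) and (3.4),
$$\|\bar\partial g\|_{L^2}^2\le C\varepsilon^{l-2}R^{7q+1/2}. \tag{3.5}$$

### The datum

Let $a(z)=a_0(x/R^6,y/R)$, where $a_0$ is a fixed bump function of integral $1$. We take its support so close to $0$ that $\chi=1$ and $P^2\le\varepsilon$ on $\operatorname{supp}a$. Put
$$F(t)=\Big(\frac{e^t-1}{t}\Big)^n,\qquad f=a(z)\,F(w/\varepsilon)\,d\bar z.$$
The $(0,q)$-form $f$ is smooth and $\bar\partial$-closed on $\mathbb C^n$. So it has a smooth primitive on $\mathbb C^n$, and it lies in the range of $\bar\partial$ on $L^2(\Omega)$.

Write $w=\varepsilon t$. On $\Omega\cap\operatorname{supp}f$ we have $\operatorname{Re}t<1$ and $|\xi|^2<\varepsilon(1+|t|)$. For $\operatorname{Re}t\le 1$ we have $|F|+|F'|\le C(1+|t|)^{-n}$. Therefore
$$\|f\|^2_{W^s(\Omega)}\le C\varepsilon^{l+2-2s}R^{7q} \tag{3.6}$$
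for $s=0$ and $s=1$, and by interpolation for $0\le s\le1$.

In $f\wedge g$, only the $d\bar w$ component of $\bar\partial\Theta$ contributes. For $(z,\xi)$ as above, the Cauchy–Pompeiu formula gives
$$\int_{\mathbb C}\frac{F(w/\varepsilon)}{w+6\varepsilon}\,\frac{\partial\Theta}{\partial\bar w}\,dA(w)=-\pi F(-6)\neq0.$$
Hence $|\int f\wedge g|=c\,\varepsilon^lR^{7q}$ with $c>0$.

By (2.3), (3.5) and (3.6), every $L^2$ solution of $\bar\partial u=f$ satisfies
$$\|u\|_{L^2}\ge c\,R^{12ms-1/4}\,\|f\|_{W^s}.$$
If $s<1/(48m)$, the factor on the right tends to infinity as $R\to0$. Taking $s=0$ shows that the range is not closed. If every closed form in $W^s$ had an $L^2$ solution, the minimal solution operator would be bounded by the closed graph theorem, which contradicts the same inequality. ∎

## 4. Proof of Theorem B

The implication (b)⇒(c) is trivial. We first assume (a).

### A maximum principle outside $\Omega$

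Choose balls with $\overline\Omega\subset B\Subset B'$, and put $Y=B\setminus\overline\Omega$. Let $\rho$ be a smooth defining function on $\mathbb C^n$, positive outside $\overline\Omega$, with $\rho\le1$ on $B'$. On $B'\setminus\overline\Omega$ it is comparable to the distance to $\Omega$.

Given $p\in Y$, take a nearest point of $b\Omega$. Choose a unit complex tangent vector $L=L_p$ there on which the Levi form is nonnegative. Then
$$|\partial\rho_p(L)|\le C\rho(p),\qquad H\rho_p(L)\ge-C\rho(p).$$
By (2.1), $H(\log\rho)_p(L)$ is bounded below independently of $p$. So we can choose constants $A,A'$ such that
$$\sigma=\log\rho+A|z|^2-A'$$
is negative on $B'\setminus\overline\Omega$ and satisfies
$$H\sigma_p(L_p)\ge1,\qquad|\partial\sigma_p(L_p)|\le C_1\qquad(p\in Y). \tag{4.1}$$
No continuity of $p\mapsto L_p$ will be needed. This is the advantage over integration by parts.

**Lemma 4.1.** *Let $\Lambda$ be smooth on $(-\infty,0]$, with $|\Lambda''|\le1$, $|\Lambda'''|\le1$ and $\Lambda'\ge5+C_1^2|\Lambda''|$. Put $\Phi=\Lambda\circ\sigma$. There is a constant $C$ such that*
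$$\sup_Ye^\Phi|h|\le C\sup_Y\rho^{-4}e^\Phi|\bar\partial h|\qquad\text{for all }h\in C_c^\infty(B).$$

*Proof.* Call the two suprema $M$ and $S$, and assume $M>0$. Since $e^\Phi=O(\rho^5)$, $M$ is attained at some $p\in Y$. By (2.1) and (4.1), $H\Phi_p(L_p)\ge5$.

We have $\Lambda'(\sigma)=O(1+|\log\rho|)$. So the derivatives of $\Phi$ of orders $1$, $2$ and $3$ are $O(\rho^{-4})$. Put $r=c\rho(p)^4$ with a small constant $c>0$ independent of $p$, and consider the disc $p+tL_p$, $|t|\le r$. This disc lies in $B'\setminus\overline\Omega$. On it, $\Phi$ and $\log\rho$ oscillate by at most $1$, and $\Phi-|t|^2$ is subharmonic in $t$.

By the Cauchy–Pompeiu formula, $h=h_0+h_1$ on the disc, where $h_0$ is holomorphic inside and continuous up to the edge, and $|h_1|\le2r\sup|\partial h/\partial\bar t|$. Hence
$$e^\Phi|h_1|\le Cr\rho(p)^4S=C'r^2S.$$
The function $|h_0|e^{\Phi-|t|^2}$ is subharmonic, and $e^\Phi|h|\le M$ on the disc. The maximum principle gives
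$$M-C'r^2S\le e^{-r^2}(M+C'r^2S).$$
Since $1-e^{-r^2}\ge r^2/2$, we obtain $M\le4C'S$. ∎

### Proof of (a)⇒(b)

Extend $f$ to a smooth form $\tilde f$ with compact support in $B$, and write $\bar\partial\tilde f=\gamma\,d\bar z$. The function $\gamma$ vanishes on $\overline\Omega$, so $\gamma=O(\rho^k)$ on $Y$ for every $k$.

*Choice of the weight.* Put $s_0=5+C_1^2$. Choose $0>t_1>t_2>\cdots$, with large gaps, such that $|\gamma|\le e^{(s_0+k)\sigma}$ wherever $\sigma\le t_k$. Let $\Lambda(0)=0$ and $\Lambda'=s_0$ on $[t_1,0]$. Let $\Lambda'$ pass smoothly and monotonically from $s_0+k-1$ at $t_k$ to $s_0+k$ at $t_{k+1}$.

If the gaps are large enough, this can be done so that Lemma 4.1 applies. Since $\Lambda(t)\ge(s_0+k)t$ on $[t_{k+1},0]$ and $\Lambda'(t)\to\infty$ as $t\to-\infty$, we have
$$|\gamma|\le Ce^\Phi,\qquad e^\Phi=O(\rho^k)\quad\text{for every }k.$$

*A closed extension.* By Lemma 4.1,
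$$\Big|\int\gamma h\,dV\Big|\le C\sup_Y\rho^{-4}e^\Phi|\bar\partial h|\qquad(h\in C_c^\infty(B)).$$
The coefficients of $\rho^{-4}e^\Phi\bar\partial h$ belong to $C_0(Y)$. By the Hahn–Banach and Riesz theorems, there are finite measures $\nu_j$ on $Y$ such that
$$\int\gamma h\,dV=\sum_j\int_Y\frac{\partial h}{\partial\bar z_j}\,\rho^{-4}e^\Phi\,d\nu_j.$$
Thus there is a $(0,n-1)$-current $v$ on $B$, whose coefficients are measures carried by $Y$, with
$$\bar\partial v=\bar\partial\tilde f\ \text{ on }B,\qquad\int_Y\rho^{-k}\,d|v|<\infty\quad\text{for every }k. \tag{4.2}$$
The current $T=\tilde f-v$ is $\bar\partial$-closed on $B$ and equals $f$ on $\Omega$.

*The solution.* Let $\chi\in C_c^\infty(B)$ equal $1$ on a ball $B_0\supset\overline\Omega$. Let $\bar\partial^*$ be the formal adjoint of $\bar\partial$. Let $E$ be the multiple of $|z|^{2-2n}$ that is a fundamental solution of $\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$. Then
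$$\chi T=\bar\partial u_0+\bar\partial^*\big(E*(\bar\partial\chi\wedge T)\big),\qquad u_0=\bar\partial^*\big(E*(\chi T)\big).$$
The last term in the first equation is smooth and $\bar\partial$-closed on $B_0$. So it equals $\bar\partial u_1$ with $u_1$ smooth on $B_0$. Then $u=u_0+u_1$ solves $\bar\partial u=f$ on $\Omega$.

It remains to check the contribution of $v$ to $u_0$. For $z\in\overline\Omega$ and $\zeta\in Y$ we have $|z-\zeta|\ge c\rho(\zeta)$. Hence the derivatives of $E(z-\zeta)$ of order $k+1$ are $O(\rho(\zeta)^{-(2n-1+k)})$. By (4.2) and dominated convergence, all derivatives of $u_0$ extend continuously to $\overline\Omega$. This proves (b).

*Finite smoothness.* Put $s=k+2n+3$ and let $f\in C^{s+1}(\overline\Omega)$. Using a bounded extension operator, we have $|\gamma|\le C\|f\|_{C^{s+1}}\rho^s$. The same argument with $\Lambda(t)=st$ gives
$$\int_Y\rho^{-(2n-1+k)}\,d|v|\le C\|f\|_{C^{s+1}}.$$
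This bounds $u_0$ in $C^k(\overline\Omega)$. Interior estimates on a slightly smaller ball than $B_0$ bound a suitable choice of $u_1$.

### Proof of (c)⇒(a)

Suppose the Levi form is negative definite at $p$. Then the complement of $\overline\Omega$ is strictly pseudoconvex at $p$. Its Levi polynomial gives a ball $U$ about $p$ and a holomorphic function $h$ with
$$h(p)=0,\qquad dh(p)\ne0,\qquad\operatorname{Re}h\le-|z-p|^2\ \text{ on }U\setminus\Omega.$$

Choose points $p_j\to p$ in $U\setminus\overline\Omega$ with $h(p_j)$ real. Let $\beta_j$ be a radial bump function centered at $p_j$, of integral $1$, with very small support in $U\setminus\overline\Omega$. Choose $c_j>0$ decreasing so fast that $\gamma=\sum c_j\beta_j\in C_c^\infty(U)$. By the mean value property,
$$I(t):=\int\gamma e^{th}\,dV=\sum_jc_je^{th(p_j)}.$$
Since $h(p_j)\to0$, this does not decay exponentially as $t\to+\infty$.

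Take a smooth form $f$ on $\mathbb C^n$ with $\bar\partial f=\gamma\,d\bar z$. It is closed on $\Omega$. Let $u$ be given by (c). Then $v=f-\bar\partial u$ is supported in $\mathbb C^n\setminus\Omega$, and $\bar\partial v=\gamma\,d\bar z$.

Let $\chi\in C_c^\infty(U)$ equal $1$ near $\operatorname{supp}\gamma$, a set which contains $p$. Then $I(t)$ is a constant multiple of $\langle v\wedge\bar\partial\chi,\,e^{th}dz\rangle$. The current $v\wedge\bar\partial\chi$ has compact support in $\{\operatorname{Re}h<0\}$. So $I(t)$ decays exponentially, a contradiction. ∎

## 5. A loop of handlebodies

We use one classical fact from knot theory [BuZ, Ch. 5]. The exterior of the figure-eight knot fibers smoothly over $\mathbb R/\mathbb Z$. The fiber is a torus with an open disc removed, and the monodromy on its first homology has characteristic polynomial $t^2-3t+1$. The eigenvalues are $\lambda^{\pm1}$, where
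$$\lambda=\tfrac12(3+\sqrt5)>1.$$
Placing the point at infinity on the knot, we obtain a smooth $1$-periodic family of compact oriented surfaces with boundary $F_\theta\subset\mathbb R^3$.

We thicken these surfaces to solid bodies whose boundaries have a positive principal curvature everywhere. Below, $D^2$ is the real Hessian on $\mathbb R^3$.

**Lemma 5.1.** *There is a smooth function $\varrho(y,\theta)=\varrho_\theta(y)$ on $\mathbb R^3\times\mathbb R$, $1$-periodic in $\theta$ and equal to $2$ for large $|y|$, with the following properties.*

*(i) At each point of $\{|\varrho|\le1\}$ we have $\nabla\varrho_\theta\ne0$, and $D^2\varrho_\theta(v,v)>0$ for some $v\perp\nabla\varrho_\theta$.*

*(ii) There is a smooth vector field on $\mathbb R^3$, $1$-periodic in time and supported in a fixed ball, whose flow $\Psi_\theta$ maps $\{\varrho_0<-1\}$ onto $\{\varrho_\theta<-1\}$.*

*(iii) There are a closed $2$-form $\alpha$ and a $1$-form $\beta$ on $\mathbb R^3$, both smooth and compactly supported, with $\operatorname{supp}\alpha\subset\{\varrho_0>1\}$, $\operatorname{supp}d\beta\subset\{\varrho_0<-1\}$, and*
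$$\int_{\mathbb R^3}\alpha\wedge(\Psi_K^{-1})^*\beta=\lambda^K\qquad(K=1,2,\dots).$$

*Proof.* **Step 1: thin subsurfaces.** Give $F_\theta$ the induced metric. Solve $\Delta g^0=1$ on $F_\theta$ with zero boundary values. The field $-\nabla g^0$ has divergence $-1$, and by Hopf's lemma it points strictly inward along the boundary.

Let $S_\theta$ be the image of $F_\theta$ under the time-$T$ flow of this field. The $S_\theta$ form a smooth periodic family of compact subsurfaces. Each inclusion $S_\theta\subset F_\theta$ is a homotopy equivalence, and $S_\theta$ has area $O(e^{-T})$.

Now solve $\Delta g=1$ on $S_\theta$ with zero boundary values. The Green function of $S_\theta$ is dominated by that of $F_\theta$. The latter is bounded in $L^2$, uniformly in the pole and in $\theta$. By the Cauchy–Schwarz inequality, $0\le-g\le Ce^{-T/2}$. For large $T$, the function $h=e^g-1$ therefore satisfies
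$$-Ce^{-T/2}\le h\le0,\qquad\Delta h=e^g(1+|\nabla g|^2)\ge\tfrac12(1+|\nabla h|^2). \tag{5.1}$$
It depends smoothly and periodically on $\theta$. It is negative in the interior of $S_\theta$, and $\nabla h\neq0$ on $bS_\theta$.

**Step 2: thickening.** Use normal coordinates $(x,t)\mapsto x+t\nu_\theta(x)$ near $F_\theta$, where $\nu_\theta$ is the unit normal. For a constant $\kappa\ge1$, put
$$X_\theta=\{(x,t):x\in S_\theta,\ h(x)+\kappa t^2\le0\}.$$
For large $T$, this is a smooth periodic family of compact domains with smooth boundary. Each $X_\theta$ deformation retracts onto $S_\theta$.

By (5.1), at each $x\in S_\theta$ there is a unit tangent vector $e$ with
$$\operatorname{Hess}h(e,e)\ge\tfrac14(1+|\nabla h|^2).$$
Let $\Sigma$ be the difference between the Euclidean connection and the product connection in the coordinates $(x,t)$. Then $\Sigma(\partial_t,\partial_t)=0$, and $\Sigma(e,\partial_t)$ is bounded and tangential. The vector $\Sigma(e,e)$ has bounded normal part and tangential part $O(|t|)$. So for $V=ae+b\,\partial_t$,
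$$D^2(h+\kappa t^2)(V,V)\ge\tfrac14(1+|\nabla h|^2)a^2+2\kappa b^2-C_0|\nabla h||ab|-C_0|t|(|\nabla h|+\kappa)a^2 .$$
Here $C_0$ depends only on the surfaces $F_\theta$, and not on $T$ or $\kappa$.

Fix $\kappa=C_0^2+1$. Since $C_0|\nabla h||ab|\le\frac18|\nabla h|^2a^2+2C_0^2b^2$, the right side is at least
$$\Big(\tfrac18(1+|\nabla h|^2)-C_0|t|(|\nabla h|+\kappa)\Big)a^2+2b^2 .$$
On $X_\theta$ we have $t^2\le Ce^{-T/2}$. Fix $T$ so large that this expression is positive for $(a,b)\ne0$.

At a point of $bX_\theta$, the plane spanned by $e$ and $\partial_t$ meets the tangent plane in at least a line. So $bX_\theta$ has a positive principal curvature at every point.

Let $\varrho_\theta$ be a large multiple of the signed distance to $bX_\theta$, negative inside. Truncate it smoothly and monotonically to $\pm2$, leaving values near $[-1,1]$ unchanged. By compactness, (i) holds.

**Step 3: monodromy.** Take the field $-(\partial_\theta\varrho)\nabla\varrho_\theta/|\nabla\varrho_\theta|^2$ near $\{|\varrho|\le1\}$ and cut it off. Its flow carries $\{\varrho_0=c\}$ to $\{\varrho_\theta=c\}$ for $|c|\le1$. This gives (ii). By periodicity, $\Psi_K=(\Psi_1)^K$.

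Put $W=\{\varrho_0<-1\}$, which is $X_0$ with a collar removed. The inclusions $X_\theta\supset S_\theta\subset F_\theta$ are homotopy equivalences depending periodically on $\theta$. So $\Psi_1$ acts on $H_1(W;\mathbb R)\cong H^2_c(W;\mathbb R)$ with eigenvalues $\lambda^{\pm1}$. On $H^2_c$ the action is $(\Psi_1^{-1})^*$.

Represent an eigenvector for $\lambda$ by a closed $2$-form with compact support in $W$. Since $H^2_c(\mathbb R^3)=0$, this form is $d\beta$ with $\beta$ compactly supported. By Alexander duality, the linking pairing
$$H^2_c(\{\varrho_0>1\})\times H^2_c(W)\to\mathbb R,\qquad([\alpha],[d\beta])\mapsto\int\alpha\wedge\beta,$$
is well defined and nondegenerate. Choose $\alpha$ with $\int\alpha\wedge\beta=1$. This gives (iii). ∎

By Gronwall's inequality, the derivatives of $(y,\theta)\mapsto\Psi_\theta^{-1}(y)$ of each order $k\geq1$ are $O(e^{C_kK})$ for $0\le\theta\le K$.

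## 6. Proof of Theorem C

We run $K$ times around the loop of Lemma 5.1. The derivatives of the resulting boundary grow only polynomially in $K$, while a linking number grows like $\lambda^K$.

Call a family of functions or forms indexed by $K$ *polynomially bounded* if, for each $k$, its $C^k$ norms are $O(K^{C_k})$.

### The model

**Proposition 6.1.** *Let $q\ge4$, and use coordinates $(z,w)\in\mathbb C^{q+1}\times\mathbb C$. There are $R_0,c>0$ such that for every large integer $K$ there exist a smooth function $\varphi_K:\mathbb C^{q+1}\to[-1,0]$, a smooth $\bar\partial$-closed $(0,q)$-form $f_K$ on $\mathbb C^{q+2}$, and a smooth compactly supported $(q+2,2)$-form $g_K$, with these properties.*

1. *$\operatorname{ind}\varphi_K\le q-1$.*
2. *Both forms are supported in $\{|z|<R_0\}$. On $\operatorname{supp}g_K$ we have $|w|\le3K$ and $\operatorname{Re}w+\varphi_K\le-K^{-2}$.*
3. *The following are polynomially bounded: $\varphi_K$ on each fixed ball, $f_K$ on $\{\operatorname{Re}w+\varphi_K\le0\}$, and $\bar\partial g_K$.*
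4. *$|\int f_K\wedge g_K|\ge c\lambda^K$.*

*Proof.* Write $z=(\zeta,\eta)\in\mathbb C^{q-2}\times\mathbb C^3$. Since $q-2\ge2$, we may define
$$Q(\zeta)=\big(|\zeta_1|^2-|\zeta_2|^2,\ 2\operatorname{Re}(\zeta_1\bar\zeta_2),\ 2\operatorname{Im}(\zeta_1\bar\zeta_2)\big)\in\mathbb R^3.$$
For every $N\in\mathbb R^3$, both $|N|$ and $-|N|$ are eigenvalues of the Hermitian form $N\cdot Q$.

Fix a smooth function $\vartheta(\zeta)$ with values in $[0,1]$, equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. Fix a smooth nondecreasing $G$ with $G=-1$ on $(-\infty,-1]$ and $G=0$ on $[1,\infty)$. Where $\eta_1\eta_2\eta_3\ne0$, define
$$y_j=K^3\big(\log|\eta_j|-Q_j(\zeta)\big),\qquad\theta=K\vartheta(\zeta),\qquad r=\varrho(y,\theta),\qquad\varphi_K=G(r).$$

If $\zeta$ and $y$ stay bounded, so do the $|\eta_j|^{\pm1}$, uniformly in $K$. Hence $\varphi_K$ extends smoothly by zero across $\{\eta_1\eta_2\eta_3=0\}$. Since $\varrho$ is periodic in $\theta$, $\varphi_K$ is polynomially bounded on each ball.

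**The index.** It suffices to consider points where $|r|\le1$. Describe a $(1,0)$-vector $V$ by its $\zeta$-component $s$ and by $v=\partial y(V)\in\mathbb C^3$. The map $V\mapsto(s,v)$ is a complex linear isomorphism. The functions $\log|\eta_j|$ are pluriharmonic, so the chain rule gives
$$\partial r(V)=\nabla\varrho_\theta\cdot v+O(K|s|),$$
$$Hr(V)=D^2\varrho_\theta(v,\bar v)-K^3\,\nabla\varrho_\theta\cdot Q(s)+O(K|s||v|+K^2|s|^2).$$

By Lemma 5.1(i) and compactness, there is a uniform $c_0>0$ such that $|\nabla\varrho_\theta|\ge c_0$, and such that some real unit vector $v_1\perp\nabla\varrho_\theta$ has $D^2\varrho_\theta(v_1,v_1)\ge c_0$. Put $V_1=(0,v_1)$.

Choose a unit vector $s$ with $-\nabla\varrho_\theta\cdot Q(s)=|\nabla\varrho_\theta|$. Then choose $v_2=O(K)$ so that $V_2=(s,v_2)$ satisfies $\partial r(V_2)=0$.

The vectors $V_1,V_2$ span a complex $2$-plane in $\ker\partial r$. In this basis, the diagonal entries of $Hr$ are at least $c_0$ and $c_0K^3-O(K^2)$. The off-diagonal entries are $O(K)$. So $Hr$ is positive definite on this plane for large $K$. By (2.1), $H\varphi_K\ge0$ on it. The plane has codimension $q-1$, which proves (1).

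**The datum.** Fix a nonzero bump function $a(\zeta)\ge0$ supported in $\{|\zeta|<1\}$. Let $y^*\alpha$ be the pullback of $\alpha$ by $z\mapsto y$, and put
$$f_K=e^{K^2w}\,a(\zeta)\,d\bar\zeta\wedge(y^*\alpha)^{0,2}.$$
The $(0,2)$-part of a $d$-closed $2$-form is $\bar\partial$-closed, so $\bar\partial f_K=0$.

Near the support of $f_K$ we have $\theta=K$ and $\varrho_K(y)=\varrho_0(y)>1$. So $\varphi_K=0$ there. Hence $\operatorname{Re}w\le0$ on $\operatorname{supp}f_K\cap\{\operatorname{Re}w+\varphi_K\le0\}$, which gives the bound on $f_K$ in (3).

**The test form.** Let $\tilde\beta$ be the pullback of $\beta$ by the map $z\mapsto\Psi^{-1}_{\theta(z)}(y(z))$. Choose $\chi\in C_c^\infty(\mathbb C^{q-2})$ equal to $1$ for $|\zeta|\le3$. Choose $\kappa\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Put
$$\Theta=\tau\big(K^2(\operatorname{Re}w+\varphi_K)\big),\qquad\omega=d\zeta\wedge\frac{d\eta}{\eta_1\eta_2\eta_3}\wedge dw,$$
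$$g_K=e^{-K^2w+w^2}\,\chi(\zeta)\,\kappa(\operatorname{Im}w/K)\;d\Theta\wedge\tilde\beta\wedge\omega .$$
Because $\omega$ is a holomorphic volume form, $g_K$ has type $(q+2,2)$ and $\bar\partial g_K=dg_K$.

On the supports of $f_K$ and $g_K$, both $\zeta$ and $y$ are bounded independently of $K$. On $\operatorname{supp}g_K$ we also have $|\operatorname{Im}w|\le2K$ and
$$-2K^{-2}\le\operatorname{Re}w+\varphi_K\le-K^{-2}.$$
This proves (2). It also shows that, on $\operatorname{supp} g_K$,
$$|e^{-K^2w+w^2}|\le e^3\exp\big(K^2\varphi_K-(\operatorname{Im}w)^2\big). \tag{6.1}$$

The form $\tilde\beta$ has $C^k$ norm $O(e^{C_kK})$ on this support. Apart from $\tilde\beta$ and the exponential, all factors of $g_K$ are polynomially bounded. Each derivative of the exponential costs only a factor $O(K^2)$.

The form $dg_K$ is a sum of three terms.

* *The term containing $d\chi$.* Here $\theta=0$, so $\tilde\beta=y^*\beta$ is polynomially bounded. By (6.1), so is the whole term.
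* *The term containing $\kappa'$.* Here $|\operatorname{Im}w|\ge K$. By (6.1), its $C^k$ norm is $O(e^{C_kK-K^2})$.
* *The term containing $d\tilde\beta$.* By Lemma 5.1(ii) and (iii), here $\varrho_\theta(y)<-1$, so $\varphi_K=-1$. By (6.1), its $C^k$ norm is again $O(e^{C_kK-K^2})$.

This completes the proof of (3).

**The pairing.** Near $\operatorname{supp}f_K$ we have
$$\chi=1,\qquad\Theta=\tau(K^2\operatorname{Re}w),\qquad\tilde\beta=y^*(\Psi_K^{-1})^*\beta.$$
In $f_K\wedge g_K$, the factor $\omega$ allows us to replace $(y^*\alpha)^{0,2}$ by $y^*\alpha$.

Use $(\zeta,y,\arg\eta,w)$ as coordinates. Modulo the differentials of $\zeta$, $\bar\zeta$ and $y$, we have $d\eta_j/\eta_j=i\,d\arg\eta_j$. So, up to sign, $\int f_K\wedge g_K$ equals
$$(2\pi i)^3\int a\,d\bar\zeta\wedge d\zeta\;\cdot\int_{\mathbb R^3}\alpha\wedge(\Psi_K^{-1})^*\beta\;\cdot\int_{\mathbb C}e^{w^2}\kappa(\operatorname{Im}w/K)\,d\Theta\wedge dw .$$
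The first integral is a nonzero constant. The second is $\lambda^K$. As $K\to\infty$, the third tends to $-i\int_{\mathbb R}e^{-t^2}dt\ne0$. This proves (4). ∎

### Making the models compactly supported

Let $\mu$ be smooth and convex, with $\mu(t)=\max(t,0)$ for $|t|\ge1$. Put $b=|z|^2-R_0^2-2$, and form the regularized maximum
$$\psi_K=\varphi_K+\mu(b-\varphi_K).$$
Since $0\le\mu'\le1$ and
$$H\psi_K=(1-\mu')H\varphi_K+\mu'Hb+\mu''|\partial(b-\varphi_K)|^2,$$
we have $\operatorname{ind}\psi_K\le q-1$. Also $\psi_K=\varphi_K$ for $|z|\le R_0$, $\psi_K=b$ where $b\ge1$, and $\psi_K\le1$ where $b\le1$.

Let $\Gamma$ be smooth and nondecreasing, with $\Gamma(t)=t-3$ for $t\le2$ and $\Gamma(t)=0$ for $t\ge4$. Put $\Phi_K=\Gamma(\psi_K)$.

Where $\psi_K<2$, we have $\Phi_K=\psi_K-3$. Where $\psi_K>1$, we have $\Phi_K=\Gamma(b)$, which has index at most $1$ by (2.1). Thus $\operatorname{ind}\Phi_K\le q-1$ everywhere.

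The $\Phi_K$ are supported in a fixed ball and are polynomially bounded. They equal $\varphi_K-3$ for $|z|\le R_0$.

### The domain

Let $p_K=(1/K,0,\dots,0)\in\mathbb C^{q+1}$. For a large $K_0$, put
$$\Phi(z)=\sum_{K\ge K_0}e^{-\sqrt K}\,\Phi_K\big(K^3(z-p_K)\big).$$
The summands have disjoint supports, and the series converges in every $C^k$. So $\Phi$ is smooth, vanishes to infinite order at $0$, and has index at most $q-1$.

Put $l=n-q-2\ge0$ and $Z=(z,\xi,w)\in\mathbb C^{q+1}\times\mathbb C^l\times\mathbb C$. Define
$$\Omega=\big\{\operatorname{Re}w+\Phi(z)+|Z|^2e^{-1/|Z|^2}<0\big\}.$$

The function $te^{-1/t}$ is convex and has positive derivative for $t>0$. So the last term is convex, and it is strictly plurisubharmonic away from $0$. Without $\Phi$, the inequality defines a smooth bounded convex domain. As $K_0\to\infty$, $\Phi\to0$ in every $C^k$. Hence for large $K_0$ the set $\Omega$ is a smooth bounded domain, diffeomorphic to a ball, with $0\in b\Omega$.

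The Levi form vanishes at $0$. By (2.2), it has at least $n-q$ positive eigenvalues at every other boundary point. This proves (a).

### The unsolvable equation

Define holomorphic affine maps
$$A_K(Z)=(z',w')=\big(K^3(z-p_K),\ e^{\sqrt K}w-3\big).$$
Whenever $|z'|\le R_0$,
$$\operatorname{Re}w+\Phi(z)=e^{-\sqrt K}\big(\operatorname{Re}w'+\varphi_K(z')\big). \tag{6.2}$$

Let $\nu_K$ be an $(l,l)$-form in $\xi$ of integral $1$, supported in $\{|\xi|\le1/K\}$ and obtained by dilating a fixed form. Put
$$\hat f_K=A_K^*f_K,\qquad\hat g_K=A_K^*g_K\wedge\nu_K .$$

On $\operatorname{supp}\hat g_K$, for large $K$, we have $|Z|\le3/K$. By (6.2), the defining function of $\Omega$ is there at most
$$-K^{-2}e^{-\sqrt K}+e^{-K^2/9}<0.$$
So the $\hat g_K$ are $(n,n-q)$-forms with compact support in $\Omega$, and their supports shrink to $0$.

We have $\overline\Omega\subset\{\operatorname{Re}w+\Phi\le0\}$. So (6.2) and Proposition 6.1(3) give, for each $k$,
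$$\|\hat f_K\|_{C^k(\overline\Omega)}+\|\bar\partial\hat g_K\|_{C^k}\le e^{C_k\sqrt K}. \tag{6.3}$$
Therefore
$$f=\sum_{K\ge K_0}\lambda^{-K/2}\hat f_K$$
converges in $C^\infty(\overline\Omega)$ to a $\bar\partial$-closed $(0,q)$-form.

For $J\ne K$, the supports of $\hat f_J$ and $\hat g_K$ are disjoint. By Proposition 6.1(4),
$$\Big|\int f\wedge\hat g_K\Big|=\lambda^{-K/2}\Big|\int f_K\wedge g_K\Big|\ge c\lambda^{K/2}.$$

Suppose $u$ is a current on a neighborhood $U$ of $0$ with $\bar\partial u=f$ on $U\cap\Omega$. Near $0$, $u$ has some finite order $k$. By (2.3) and (6.3), for all large $K$,
$$c\lambda^{K/2}\le C\|\bar\partial\hat g_K\|_{C^k}\le Ce^{C_k\sqrt K}.$$
This is impossible because $\lambda>1$, which proves (b). ∎

## References

[AG] A. Andreotti and H. Grauert, Théorèmes de finitude pour la cohomologie des espaces complexes, *Bull. Soc. Math. France* 90 (1962).

[BZ] L. Baracco and G. Zampieri, Regularity at the boundary for $\bar\partial$ on $Q$-pseudoconvex domains, *J. Anal. Math.* 95 (2005).

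[BuZ] G. Burde and H. Zieschang, *Knots*, de Gruyter, 1985.

[CHR] D. Chakrabarti, P. S. Harrington and A. Raich, The $\bar\partial$-problem on $Z(q)$-domains, *Pacific J. Math.* 342 (2026), 1–35.

[CS] S.-C. Chen and M.-C. Shaw, *Partial Differential Equations in Several Complex Variables*, AMS/International Press, 2001.

[EV] M. G. Eastwood and G. Vigna Suria, Cohomologically complete and pseudoconvex domains, *Comment. Math. Helv.* 55 (1980).

[FK] G. B. Folland and J. J. Kohn, *The Neumann Problem for the Cauchy–Riemann Complex*, Princeton University Press, 1972.

[HR1] P. S. Harrington and A. Raich, Closed range for $\bar\partial$ and $\bar\partial_b$ on bounded hypersurfaces in Stein manifolds, *Ann. Inst. Fourier* 65 (2015); arXiv:1106.0629.

[HR2] P. S. Harrington and A. Raich, Boundary invariants and the closed range property for $\bar\partial$, arXiv:1805.05793.

[HR3] P. S. Harrington and A. Raich, Strong closed range estimates: necessary conditions and applications, arXiv:1904.09345.

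[HN] B. Helffer and F. Nier, *Hypoelliptic Estimates and Spectral Theory for Fokker–Planck Operators and Witten Laplacians*, Lecture Notes in Math. 1862, Springer, 2005.

[Ho] L.-H. Ho, $\bar\partial$-problem on weakly $q$-convex domains, *Math. Ann.* 290 (1991).

[Hö] L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, *Acta Math.* 113 (1965).

[HM] L. R. Hunt and J. J. Murray, $q$-plurisubharmonic functions and a generalized Dirichlet problem, *Michigan Math. J.* 25 (1978).

[K] J. J. Kohn, Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds, *Trans. Amer. Math. Soc.* 181 (1973).

[M] V. Michel, Sur la régularité $C^\infty$ du $\bar\partial$ au bord d'un domaine de $\mathbb C^n$ dont la forme de Levi a exactement $s$ valeurs propres strictement négatives, *Math. Ann.* 295 (1993).

[Z] G. Zampieri, $q$-pseudoconvexity and regularity at the boundary for solutions of the $\bar\partial$-problem, *Compositio Math.* 121 (2000).
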